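\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\rmlabel{\upshape({\itshape\roman*\,})}
\def\alabel{\upshape({\itshape\alph*\,})}
\let\lra=\longrightarrow
\let\phi=\varphi
\DeclareMathOperator{\dom}{dom}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cC}{\mathscr C}
\newcommand{\cP}{\mathscr P}
\newcommand{\bff}{\mathbf f}
\newcommand{\bF}{\mathbf F}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\rest}{{\restriction}}

\begin{document}
\title[Triangles and infinitely many colours]{Unavoidable subgraphs of Ramsey graphs for triangles and infinitely many colours}
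\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that a finite graph occurs in every graph that is not a countable union of triangle-free graphs if and only if it is $3$-colourable. This solves the triangle case of a problem of Erd\H os and Hajnal, which compares edge colourings using finitely many and countably many colours.
\end{abstract}

\maketitle

\section{Introduction}

For graphs $H$, $F$ and a cardinal $\kappa$ we write
\[
	H\lra (F)_\kappa
\]
if every colouring of the edges of $H$ with $\kappa$ colours produces a monochromatic copy of~$F$. Copies need not be induced. Thus $H\lra(K_3)_{\aleph_0}$ means that $H$ is not a union of countably many triangle-free graphs.

We are interested in the finite subgraphs that such a relation forces on $H$. For vertex colourings the corresponding question was answered by Erd\H os and Hajnal~\cite{EH66}: a finite graph occurs in every uncountably chromatic graph if and only if it is bipartite. Our main result, Theorem~\ref{thm:main}, leads to the analogous characterisation for edge colourings and triangles. We first recall what is known for finitely and for infinitely many colours.

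\subsection{Finitely many colours}
Folkman~\cite{Fo70} constructed a $K_4$-free graph $H$ with $H\lra(K_3)_2$, and Ne\v set\v ril and R\"odl~\cite{NR76} did so for any finite number of colours. Much more follows from the girth Ramsey theorem of Reiher and R\"odl~\cite{RR}. A \emph{forest of triangles} is a graph built by adding triangles one at a time, each meeting the union of the earlier ones in at most one vertex or in a common edge. For triangles, \cite[Theorem~1.6]{RR} says the following.

\begin{thm}[Reiher and R\"odl]\label{thm:grt}
For all positive integers $q$ and $m$ there is a graph $H$ with $H\lra(K_3)_q$ such that every subgraph of $H$ with at most $m$ vertices is contained in a forest of triangles. \qed
\end{thm}

\subsection{Infinitely many colours}
Theorem~\ref{thm:grt} fails when $q$ is replaced by $\aleph_0$. Let us call a pair $(Q,F)$ of finite graphs \emph{separating} if
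\begin{enumerate}[label=\alabel]
\item\label{it:sepa} for every finite $q$ some $Q$-free graph $H$ satisfies $H\lra(F)_q$,
\item\label{it:sepb} but no $Q$-free graph $H$ satisfies $H\lra (F)_{\aleph_0}$.
\end{enumerate}
Erd\H os and Hajnal asked which pairs are separating (see~\cite{E87} and~\cite[Problem~596]{Bl}). The standard example is $(C_4,C_6)$, for which~\ref{it:sepa} follows from~\cite{NR87} and~\ref{it:sepb} from~\cite{EH66}. The best known instance of the problem concerns the pair $(K_4,K_3)$ and goes back to~\cite{EH67} (see also~\cite[Problem~595]{Bl}). Shelah~\cite{Sh89} showed by forcing that, consistently, there is a $K_4$-free graph $H$ with $H\lra(K_3)_{\aleph_0}$, and Komj\'ath and Shelah~\cite{KS93} obtained a consistent partition theorem preserving the absence of cliques in general. In ZFC, Hajnal~\cite{Ha91} proved the induced Ramsey theorem for finite graphs and infinitely many colours.

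\subsection{Main result}
We show in ZFC that all graphs of chromatic number at least four, up to any given order, can be avoided simultaneously. This includes graphs of large girth, about which the exclusion of cliques says nothing.

\begin{thm}\label{thm:main}
For every infinite cardinal $\kappa$ and every positive integer $m$ there exists a graph $H$ with the following properties:
\begin{enumerate}[label=\rmlabel]
\item\label{it:m1} $H\lra(K_3)_\kappa$.
\item\label{it:m2} Every subgraph of $H$ with at most $m$ vertices is $3$-colourable.
\end{enumerate}
\end{thm}

A routine closure argument shows that no finite $3$-colourable graph can be avoided (see Lemma~\ref{lem:oblig}). Hence we obtain a complete description of the unavoidable subgraphs.

\begin{cor}\label{cor:oblig}
Let $\kappa$ be an infinite cardinal and let $F$ be a finite $3$-colourable graph containing a triangle. A finite graph is contained in every graph $H$ with $H\lra(F)_\kappa$ if and only if it is $3$-colourable.
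\end{cor}

Together with Theorem~\ref{thm:grt} this solves the problem of Erd\H os and Hajnal for $F=K_3$.

\begin{cor}\label{cor:pairs}
For a finite graph $Q$ the pair $(Q,K_3)$ is separating if and only if $Q$ is $3$-colourable and has a $K_4$ minor.
\end{cor}

The graph in Theorem~\ref{thm:main} is built in $m$ rounds, each of which extends our control over small sets by one vertex. For finitely many colours, iterations of this kind are familiar from the partite construction (see, e.g., Hubi\v cka and Ne\v set\v ril~\cite{HN19}). Our rounds replace vertices by transfinite words. Words were used in a related way by Li~\cite{Li} in his work on vertex colourings of triple systems, and our analysis of colourings of words rests on the end-homogeneous sequences of Erd\H os and Rado~\cite{ER56}. The inductive statement is formulated in~\S\ref{sec:atlas}. Its proof in~\S\ref{sec:construction} relies on a selection lemma of Baire category type, which is established in~\S\ref{sec:selection}. The results stated above are deduced in~\S\ref{sec:proof}.

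We do not solve the problem of Erd\H os and Hajnal for arbitrary $F$. In particular, we do not know whether ZFC proves the analogue of Theorem~\ref{thm:main} for $K_k$ and $k$-colourable subgraphs when $k\ge4$.

\section{Atlases}\label{sec:atlas}

We shall use two classical results of Erd\H os and Rado~\cite{ER56,ER60}, valid for every infinite cardinal $\nu$. The first is the partition relation $\beth_k(\nu)^+\lra(\nu^+)^{k+1}_\nu$, where $\beth_0(\nu)=\nu$ and $\beth_{k+1}(\nu)=2^{\beth_k(\nu)}$. The second is the $\Delta$-system lemma: every family of $(2^\nu)^+$ sets of size at most $\nu$ has a subfamily of the same size whose pairwise intersections all equal one set, called its root.

For an infinite cardinal $\lambda$ and an integer $r\ge1$ let $[\lambda]^r$ be the set of $r$-element subsets of~$\lambda$. Given $u\in[\lambda]^{r+1}$ we put
\[
	u^-=u\setminus\{\max u\}\quad\text{and}\quad u^+=u\setminus\{\min u\}\,.
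\]
The edges $u^-u^+$ form the \emph{shift graph} on $[\lambda]^r$. By adding a vertex $*$ adjacent to all others we obtain a graph $G_r=G_r(\lambda)$. We well-order $V(G_r)$ by putting $*$ first and ordering $[\lambda]^r$ lexicographically. This order is denoted by $\prec$, and it satisfies $u^-\prec u^+$. Note also that
\begin{equation}\label{eq:shift}
	(w^-)^+=(w^+)^-\quad\text{for every }w\in[\lambda]^{r+2}\,.
\end{equation}

An \emph{arc} of a graph is an ordered pair of adjacent vertices. We call a graph \emph{symmetric} if it has no isolated vertices and its automorphism group is transitive on arcs. Such a graph is also vertex-transitive.

\begin{lem}\label{lem:omega}
For every $m\ge1$ and every infinite $\lambda$ there is a symmetric graph $\Omega\supseteq G_{2m+1}(\lambda)$ all of whose subgraphs with at most $m$ vertices are $3$-colourable.
\end{lem}

\begin{proof}
Put $G=G_{2m+1}(\lambda)$. Consider a walk of length at most $m$ in the shift graph $G-*$. The middle element of its first vertex belongs to all vertices of the walk, and its position in them changes by exactly one in each step. So if the walk is closed, its length is even. Hence all subgraphs of $G$ with at most $m$ vertices are $3$-colourable.

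We construct $\Omega$ in $\omega$ stages, together with a set of embeddings of $G$ called \emph{sheets}. We begin with a single edge and no sheets. At each stage we orient every edge built so far as an arc $(x,y)$. For every arc $(a,b)$ of $G$ that is not yet sent to $(x,y)$ by a sheet, we attach a new sheet which sends $(a,b)$ to $(x,y)$ and otherwise uses new vertices.

In the resulting graph $\Omega$, for every arc of $G$ and every arc of $\Omega$ there is exactly one sheet sending the former to the latter. The incidence graph between edges and sheets is a tree, and $\Omega$ arises from the disjoint union of the sheets by the identifications of edges which this tree prescribes. This description does not refer to the initial edge. Therefore any map from one arc to another extends along the tree to an automorphism: once $(x,y)$ is sent to $(x',y')$, we send the sheet taking $(a,b)$ to $(x,y)$ to the sheet taking $(a,b)$ to $(x',y')$.

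Finally, a union of two $3$-colourable graphs that intersect in a clique is $3$-colourable. So attaching a sheet along an edge preserves the $3$-colourability of all induced subgraphs with at most $m$ vertices.
\end{proof}

From now until the end of \S\ref{sec:construction} we fix an infinite cardinal $\lambda$, an integer $r_0\ge1$, and a symmetric graph $\Omega\supseteq G_{r_0}(\lambda)$.

A \emph{chart} on a set $X$ is a partial map from $X$ to $V(\Omega)$, where two maps represent the same chart if they differ by an automorphism of $\Omega$. For charts $f$, $g$ we write $f\le g$ if some representative of $g$ extends some representative of $f$. This is a partial order. An \emph{atlas} on~$X$ is a set $\cA$ of charts on $X$, and $\cA^{(n)}$ denotes the set of all sequences $\bff=(f_1,\dots,f_n)$ in $\cA$ with $f_1\le\dots\le f_n$. We are concerned with one local and one global property of atlases.

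\begin{dfn}
An atlas $\cA$ on $X$ is \emph{$j$-flat} if for every $S\subseteq X$ with $|S|\le j$ there is a map $d\colon S\lra V(\Omega)$ such that every $f\in\cA$ has a representative agreeing with $d$ on $S\cap\dom f$.
\end{dfn}

\begin{dfn}
An atlas $\cA$ on $X$ is \emph{$(r,n,\kappa)$-rich} if for every colouring
\[
	c\colon X\times\cA^{(n)}\times X\lra\kappa
\]
there are points $x_s\in X$ for $s\in V(G_r)$, charts $e_0\le\dots\le e_n$ in $\cA$, and sequences $\bff^u\in\cA^{(n)}$ for $u\in V(G_{r+1})$ such that the following hold.
\begin{enumerate}[label=\upshape(R\arabic*)]
\item\label{R1} All $x_s$ lie in $\dom e_0$, and $s\longmapsto e_0(x_s)$ is a homomorphism from $G_r$ to $\Omega$.
\item\label{R2} $e_{k-1}\le f^u_k\le e_k$ for all $u\in V(G_{r+1})$ and $1\le k\le n$.
\item\label{R3} $c(x_{u^-},\bff^u,x_{u^+})=c(x_*,\bff^*,x_{u^+})$ for all $u\in[\lambda]^{r+1}$.
\end{enumerate}
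\end{dfn}

In the proof of Theorem~\ref{thm:main} the colouring will ignore its middle argument. The sequences of charts are needed for the inductive proof of the following statement.

\begin{prop}\label{prop:atlas}
For all integers $j,n\ge1$ and every infinite cardinal $\kappa$ there is an atlas which is $j$-flat and $(r_0+j-1,n,\kappa)$-rich.
\end{prop}

\section{A selection lemma}\label{sec:selection}

In this section $\kappa$ and $\theta$ are infinite cardinals with $2^\kappa\le\theta$, and $V$ is a set. For a set $J$ let $P(J)$ consist of the partial maps from $J$ to $V$ whose domain has size at most $\theta$. An \emph{$n$-test on $J$} is a function $\phi$ assigning a colour in $\kappa$ to every sequence $\bs=(\sigma_1,\dots,\sigma_n)$ in $P(J)$ with $\sigma_1\subseteq\dots\subseteq\sigma_n$. If $J\subseteq I$, we also apply $\phi$ to such sequences in $P(I)$, by first restricting their terms to $J$.

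The next lemma attaches a set $D(\phi)$ of colours to each test. Every colour in $D(\phi)$ can be attained by a sequence chosen for this purpose alone, whereas a single sequence suffices to give many tests $\psi$ a colour in $D(\psi)$. Moreover, all these sequences can be interleaved.

\begin{lem}\label{lem:select}
For every $n\ge0$ there is a cardinal $\mu_n\ge\theta$, depending only on $n$ and $\theta$, such that one can assign to every $n$-test $\phi$ on any set $J$ two sets
\[
	D(\phi)\subseteq\kappa\quad\text{and}\quad Z(\phi)\subseteq J\,,\qquad |Z(\phi)|\le\mu_n\,,
\]
with the following properties.
\begin{enumerate}[label=\alabel]
\item\label{it:sa} If $\gamma$ is a permutation of $V$ and $\psi(\bs)=\phi(\gamma\circ\sigma_1,\dots,\gamma\circ\sigma_n)$ for all $\bs$, then $D(\psi)=D(\phi)$.
\item\label{it:sb} Let $(\phi_t)_{t\in T}$ and $\Psi$ be two families of at most $\theta$ many $n$-tests on subsets of a set $I$, where $*\notin T$, and let $i_t\in D(\phi_t)$ for $t\in T$. Suppose that the domain of $\pi_0\in P(I)$ is disjoint from $Z(\phi)$ for all tests $\phi$ in both families. Then there are $\pi_1,\dots,\pi_n\in P(I)$ and sequences $\bs^t$ for $t\in T\cup\{*\}$ with
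\[
	\pi_{k-1}\subseteq\sigma^t_k\subseteq\pi_k\qquad(1\le k\le n)
\]
such that $\phi_t(\bs^t)=i_t$ for all $t\in T$ and $\psi(\bs^*)\in D(\psi)$ for all $\psi\in\Psi$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction on $n$. A $0$-test has a single value $i$, and we set $D(\phi)=\{i\}$, $Z(\phi)=\varnothing$, and $\mu_0=\theta$. Now let $n\ge1$ and put
\[
	\nu=2^{\mu_{n-1}}\quad\text{and}\quad\mu_n=\nu^+\,.
\]

\smallskip\noindent\emph{Definition of $D(\phi)$ and $Z(\phi)$.}
Let $\phi$ be an $n$-test on $J$. Every $\sigma\in P(J)$ gives rise to an $(n-1)$-test $\phi^\sigma$ on $J\setminus\dom\sigma$, namely
\[
	\phi^\sigma(\tau_2,\dots,\tau_n)=\phi(\sigma,\sigma\cup\tau_2,\dots,\sigma\cup\tau_n)\,.
\]
For $\sigma\in P(I)$ with $I\supseteq J$ we write $\phi^\sigma$ instead of $\phi^{\sigma\rest J}$.

A \emph{position in $J$} is a pair $(\rho,Y)$ with $\rho\in P(J)$, $Y\subseteq J\setminus\dom\rho$, and $|Y|\le\nu$. Positions are extended by enlarging both entries. A map $\sigma\in P(J)$ \emph{fits} $(\rho,Y)$ if $\rho\subseteq\sigma$ and $Y\cap\dom\sigma=\varnothing$. We call a set $A\subseteq\kappa$ \emph{dense} at a position if every extension of this position is fitted by some $\sigma$ with $D(\phi^\sigma)=A$. We call $A$ \emph{persistent} for $\phi$ if for every $Y\subseteq J$ with $|Y|\le\nu$ it is dense at some extension of $(\varnothing,Y)$.

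Let $D(\phi)$ be the union of all persistent sets. This definition is invariant under permutations of $V$, so~\ref{it:sa} follows from the induction hypothesis.

For each $A$ that is not persistent we fix a set $Y_{\phi,A}$ witnessing this. For each persistent~$A$ we recursively choose a list of $\nu^+$ positions $(\rho,Y)$ at which $A$ is dense and whose sets $\dom\rho$ are pairwise disjoint. This is possible, because at every stage the earlier domains cover at most $\nu$ points. Let $Z(\phi)$ be the union of all the sets $Y_{\phi,A}$ and of the sets $Y\cup\dom\rho$ for all listed positions. Then $|Z(\phi)|\le\nu^+=\mu_n$.

\smallskip\noindent\emph{Candidates for the first terms.}
Let the data in~\ref{it:sb} be given. We say that $\sigma\in P(I)$ with $\sigma\supseteq\pi_0$ is \emph{suitable for $t\in T$} if $i_t\in D(\phi_t^\sigma)$, and \emph{suitable for $*$} if $D(\psi^\sigma)\subseteq D(\psi)$ for all $\psi\in\Psi$. We contend that for every $t\in T\cup\{*\}$ and every $Y\subseteq I\setminus\dom\pi_0$ with $|Y|\le\nu$ some map suitable for $t$ has its domain disjoint from $Y$.

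Suppose first that $t\in T$ and that $\phi_t$ is a test on $J$. Take a persistent set $A\ni i_t$. Among the $\nu^+$ positions listed for $A$ there is one, say $(\rho,Y')$, with $Y\cap\dom\rho=\varnothing$. Since $\dom\pi_0$ avoids $Z(\phi_t)$, the pair
\[
	\bigl(\rho\cup(\pi_0\rest J),\;Y'\cup(Y\cap J)\bigr)
\]
is a position extending $(\rho,Y')$. It is fitted by some $\sigma\in P(J)$ with $D(\phi_t^\sigma)=A$, and $\sigma\cup\pi_0$ is as required.

For $t=*$ we start from the position in $I$ whose first entry is $\pi_0$ and whose second entry is the union of $Y$ and all sets $Y_{\psi,A}$ with $\psi\in\Psi$. We run through the at most $\theta$ pairs $(\psi,A)$ such that $A$ is not persistent for $\psi\in\Psi$, taking unions at limit stages. If $\psi$ is a test on $J$, then the trace of the current position on $J$ extends $(\varnothing,Y_{\psi,A})$, so $A$ is not dense at this trace. Hence we can extend the position inside $J$ in such a way that no $\sigma\in P(J)$ with $D(\psi^\sigma)=A$ fits its trace. Let $\sigma$ be the first entry of the final position. Then $D(\psi^\sigma)$ is persistent for every $\psi\in\Psi$, and so $\sigma$ is as required.

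\smallskip\noindent\emph{Choice of the first terms.}
By what we have just shown, for each $t\in T\cup\{*\}$ there are suitable maps $\sigma_{t,\xi}$, $\xi<\nu^+$, such that the sets $N_{t,\xi}=\dom\sigma_{t,\xi}\setminus\dom\pi_0$ are pairwise disjoint as $\xi$ varies. Put
\[
	Z_{t,\xi}=Z(\phi_t^{\sigma_{t,\xi}})\quad\text{for }t\in T
	\qquad\text{and}\qquad
	Z_{*,\xi}=\bigcup_{\psi\in\Psi}Z(\psi^{\sigma_{*,\xi}})\,.
\]
Each $Z_{t,\xi}$ has size at most $\mu_{n-1}$ and is disjoint from $\dom\sigma_{t,\xi}$. By the $\Delta$-system lemma we may assume that for each $t$ the sets $Z_{t,\xi}$ form a $\Delta$-system with some root $R_t$.

Along a well-ordering of $T\cup\{*\}$ we now choose indices $\xi(t)$, abbreviating $N_t=N_{t,\xi(t)}$ and $Z_t=Z_{t,\xi(t)}$. We demand that
\begin{itemize}
\item $N_t$ avoids all roots as well as $N_{t'}\cup Z_{t'}$ for all earlier $t'$, and
\item $Z_t\setminus R_t$ avoids $N_{t'}$ for all earlier $t'$.
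\end{itemize}
Either demand excludes at most $\mu_{n-1}$ indices, so the choice is possible. Set $\sigma^t_1=\sigma_{t,\xi(t)}$. The sets $N_t$ are pairwise disjoint, whence $\pi_1=\bigcup_t\sigma_1^t$ belongs to $P(I)$. Moreover, $\dom\pi_1$ is disjoint from every $Z_t$.

We can therefore apply the induction hypothesis to the map $\pi_1$, the tests $\phi_t^{\sigma^t_1}$ with the colours $i_t$, and the tests $\psi^{\sigma^*_1}$ for $\psi\in\Psi$. It provides $\pi_2,\dots,\pi_n$ and the remaining terms of the sequences $\bs^t$. These satisfy $\phi_t(\bs^t)=i_t$ and $\psi(\bs^*)\in D(\psi^{\sigma_1^*})\subseteq D(\psi)$.
\end{proof}

\section{Construction of atlases}\label{sec:construction}

Proposition~\ref{prop:atlas} follows by induction on $j$ from the two lemmas of this section.

\begin{lem}\label{lem:base}
For every $n\ge1$ and every infinite $\kappa$ there is a $1$-flat, $(r_0,n,\kappa)$-rich atlas.
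\end{lem}

\begin{proof}
We use Lemma~\ref{lem:select} with $\theta=\lambda+2^\kappa$ and $V=V(\Omega)$, and we write $\mu=\mu_n$. Let $X$ be the cardinal $\beth_2(\mu^+)^+$ and let $\cA$ consist of all charts on $X$. This atlas is $1$-flat, because $\Omega$ is vertex-transitive.

Let $c\colon X\times\cA^{(n)}\times X\lra\kappa$ be given. For $x<y$ in $X$ and an arc $(a,b)$ of $G_{r_0}\subseteq\Omega$ we define an $n$-test on $X\setminus\{x,y\}$ by
\[
	\phi_{x,y,a,b}(\bs)=c(x,\bff,y)\,,
\]
where $f_k$ is the chart represented by $\sigma_k\cup\{(x,a),(y,b)\}$. Since $\Omega$ is symmetric, Lemma~\ref{lem:select}\ref{it:sa} shows that $D(x,y)=D(\phi_{x,y,a,b})$ does not depend on $(a,b)$. Let $Z(x,y)$ be the union of the sets $Z(\phi_{x,y,a,b})$ over all arcs of $G_{r_0}$. It has size at most $\mu$.

Colour each triple $x<y<z$ by $D(x,y)$ and by the truth values of the three statements
\[
	x\in Z(y,z)\,,\qquad y\in Z(x,z)\,,\qquad z\in Z(x,y)\,.
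\]
There is a homogeneous set $M$ of order type $\mu^{++}$. All three statements are false on $M$, as otherwise one of the sets $Z(x,y)$ would have at least $\mu^+$ elements. So for all $x<y$ in $M$ the set $Z(x,y)$ is disjoint from $M$, and $D(x,y)$ equals a fixed set $D$.

Choose points $x_s\in M$ for $s\in V(G_{r_0})$ that increase along $\prec$, and let $\pi_0$ be the map $x_s\longmapsto s$. Apply Lemma~\ref{lem:select}\ref{it:sb} with $T=[\lambda]^{r_0+1}\times D$, where the index $(u,i)$ carries the test $\phi_{x_{u^-},x_{u^+},u^-,u^+}$ and the colour $i$, and with $\Psi=\{\phi_{x_*,x_s,*,s}\colon s\in[\lambda]^{r_0}\}$. Let $e_k$, $\bff^{u,i}$, and $\bff^*$ be represented by $\pi_k$, $\bs^{(u,i)}$, and $\bs^*$, respectively. Since all these maps extend $\pi_0$, we have
\[
	c(x_{u^-},\bff^{u,i},x_{u^+})=i\quad\text{and}\quad c(x_*,\bff^*,x_s)\in D
\]
for all $(u,i)\in T$ and $s\in[\lambda]^{r_0}$. Now~\ref{R1}\,--\,\ref{R3} hold if we put $\bff^u=\bff^{u,i}$ with $i=c(x_*,\bff^*,x_{u^+})$.
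\end{proof}

\begin{lem}\label{lem:lift}
Let $j,r,n\ge1$ and let $\kappa$ be infinite. If there is a $j$-flat, $(r,2n+1,2^\kappa)$-rich atlas, then there is a $(j+1)$-flat, $(r+1,n,\kappa)$-rich atlas.
\end{lem}

\begin{proof}
Let $\cA$ be the given atlas, say on $X$. Denote the set of all maps from $\cA^{(2n)}$ to the power set $\cP(\kappa)$ by $\cC$. Fix a cardinal $\chi$ that is at least as large as each of $\lambda$, $2^\kappa$, $|X|$, $|\cA|$, and $|\cC|^{|X|}$. Put $\theta=(2^\chi)^+$, so that $\theta$ is regular and $\theta^\chi=\theta$. Let $\mu=\mu_n$ be the cardinal provided by Lemma~\ref{lem:select} for this $\theta$.

The elements of $V=X\times\cA\times\mu^+$ are called \emph{letters}. A letter $(x,o,\tau)$ is \emph{above} a chart $g$ if $o\ge g$. A \emph{word} is a sequence $h$ of letters whose length $\ell(h)$ is an ordinal below $\theta^+$. Let $I$ be the set of all words. The new atlas will live on
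\[
	X'=I\times X\,.
\]
For $f\in\cA$ we call a set $U\subseteq I\times\dom f$ \emph{$f$-admissible} if any two distinct points $(h,x)$, $(h',x')$ of $U$ satisfy $h\ne h'$ and the following condition: if the longest common initial segment of $h$ and $h'$ has length $\xi<\ell(h)$, then the letter $h(\xi)$ is above $f$. Such a set carries the chart $(h,x)\longmapsto f(x)$ with domain $U$. Let $\cB$ be the atlas on $X'$ consisting of all charts obtained in this way.

\begin{clm}
The atlas $\cB$ is $(j+1)$-flat.
\end{clm}

\begin{proof}
Let $S\subseteq X'$ have at most $j+1$ points. If they all have the same word, then no chart in $\cB$ is defined at two of them, and any map $d$ will do.

Otherwise let $\xi$ be the length of the longest common initial segment of all words in $S$. Pick a letter $(z,o,\tau)$ occurring in position $\xi$ of one of these words. Let $S_1$ consist of the points of $S$ whose word has this letter in position $\xi$, and let $S_2=S\setminus S_1$. Both sets are nonempty, so their projections to $X$ have size at most $j$. Let $d_1$ and $d_2$ be maps on these projections provided by the flatness of $\cA$. Fix a representative of $o$. After composing $d_1$ and $d_2$ with automorphisms, each of them agrees with it wherever both are defined. Set $d(h,x)=d_k(x)$ for $(h,x)\in S_k$.

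Consider a chart in $\cB$ given by an $f$-admissible set $U$. If $U$ meets at most one of $S_1$ and~$S_2$, then the choice of $d_1$ or $d_2$ gives the required representative. If $U$ meets both, then admissibility yields $f\le o$. In this case we represent $f$ by the restriction of our representative of $o$, and we obtain $d(h,x)=o(x)=f(x)$ for all $(h,x)\in S\cap U$.
\end{proof}

In order to prove richness, we describe some charts of $\cB$ by partial maps $\pi$ from $I$ to $V$. One may think of $\pi(h)$ as the preferred continuation of the word $h$. Given charts $f\le g$ in~$\cA$, let $U(\pi,f,g)$ be the set of all points $(h,x)\in I\times\dom f$ such that
\begin{itemize}
\item all initial segments of $h$, including $h$ itself, lie in $\dom\pi$,
\item the letter $\pi(h)$ is above $g$ and has first entry $x$, and
\item for every $\xi<\ell(h)$ the letters $h(\xi)$ and $\pi(h\rest\xi)$ are equal or both above $g$.
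\end{itemize}
Let $F(\pi,f,g)$ be the chart $(h,x)\longmapsto f(x)$ with domain $U(\pi,f,g)$.

\begin{clm}\label{clm:F}
These charts have the following properties.
\begin{enumerate}[label=\alabel]
\item\label{it:Fa} $F(\pi,f,g)\in\cB$.
\item\label{it:Fb} If $\pi\subseteq\pi'$ and $f\le f'\le g'\le g$, then $F(\pi,f,g)\le F(\pi',f',g')$.
\item\label{it:Fc} The chart $F(\pi,f,g)$ does not change if, at a single word, a value of $\pi$ above $g$ is replaced by another letter above $g$ with the same first entry.
\end{enumerate}
\end{clm}

\begin{proof}
A point of $U(\pi,f,g)$ is determined by its word. Let $h\ne h'$ be the words of two such points, and suppose that their longest common initial segment has length $\xi<\ell(h)$. If $h'=h\rest\xi$, then $\pi(h\rest\xi)$ is above $g$ by the second condition. Otherwise one of the distinct letters $h(\xi)$ and $h'(\xi)$ differs from $\pi(h\rest\xi)$, which is then above $g$ by the third condition. In both cases the third condition shows that $h(\xi)$ is above $g$, and hence above $f$. This proves~\ref{it:Fa}.

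Part~\ref{it:Fb} holds because all three conditions become weaker. For~\ref{it:Fc} observe that when $\pi(h\rest\xi)$ is above $g$, the third condition at $\xi$ says just that $h(\xi)$ is above $g$.
\end{proof}

Now let a colouring $c\colon X'\times\cB^{(n)}\times X'\lra\kappa$ be given. For $p\in X'$, $\bff\in\cA^{(2n)}$, and $y=(h,x)\in X'$ we define an $n$-test $\phi_{p,\bff,y}$ on the set of those words that are not initial segments of $h$. To this end let $\rho$ be the map on the initial segments of $h$ given by
\[
	\rho(h\rest\xi)=h(\xi)\quad\text{for }\xi<\ell(h)\qquad\text{and}\qquad\rho(h)=(x,f_{2n},0)\,,
\]
and set
\begin{equation}\label{eq:test}
	\phi_{p,\bff,y}(\bs)=c\Bigl(p,\bigl(F(\rho\cup\sigma_k,f_k,f_{2n+1-k})\bigr)_{k=1}^n,y\Bigr)\,.
\end{equation}
The middle argument belongs to $\cB^{(n)}$ by Claim~\ref{clm:F}. It is essential that this test does not depend on the letter by which we shall later continue $h$. Let $\Delta(p,y)\in\cC$ be the map $\bff\longmapsto D(\phi_{p,\bff,y})$.

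\begin{clm}\label{clm:branch}
There are a word $b$ and a map $\Gamma\colon X\times\cA\times X\lra\cC$ with the following property. For every family of pairs $(z_u,o_u)\in X\times\cA$ indexed by $u\in V(G_{r+1})$ there are points $y_u=(h_u,z_u)$ such that
\begin{enumerate}[label=\alabel]
\item\label{it:ba} $h_u$ is an initial segment of $b$, and the next letter of $b$ has the form $(z_u,o_u,\tau)$,
\item\label{it:bb} $\Delta(y_u,y_v)=\Gamma(z_u,o_u,z_v)$ whenever $u\prec v$, and
\item\label{it:bc} $Z(\phi_{y_u,\bff,y_v})$ contains no initial segment of $b$ whenever $u\prec v$ and $\bff\in\cA^{(2n)}$.
\end{enumerate}
\end{clm}

\begin{proof}
A \emph{task} is a quadruple $(A,\delta,x,o)$, where $A\subseteq\theta$, $|A|\le\chi$, $\delta\colon A\lra\cC$, and $(x,o)\in X\times\cA$. There are $\theta$ tasks. We assign them to the stages $\eta<\theta$ so that each task appears unboundedly often.

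We construct an increasing sequence of words $b_\eta$ and points $p_\eta\in X'$, starting with the empty word and taking unions at limits. Let $(A,\delta,x,o)$ be the task of stage $\eta$. If $A\subseteq\eta$ and there is a word $h$ extending $b_\eta$ such that
\[
	\Delta\bigl(p_\zeta,(h,x)\bigr)=\delta(\zeta)\quad\text{for all }\zeta\in A\,,
\]
then we choose such a word, and otherwise we take $h=b_\eta$. Put $p_\eta=(h,x)$. The sets $Z(\phi_{p_\zeta,\bff,p_\eta})$ with $\zeta<\eta$ and $\bff\in\cA^{(2n)}$ contain at most $\mu$ words altogether. So there is some $\tau<\mu^+$ such that none of these words has the letter $(x,o,\tau)$ in position $\ell(h)$. We obtain $b_{\eta+1}$ by appending this letter to $h$.

Since $\theta^+$ is regular, all these sequences are words, and so is their union $b$. For $\zeta<\eta$ no initial segment of $b$ lies in $Z(\phi_{p_\zeta,\bff,p_\eta})$. Indeed, the initial segments of the word of $p_\eta$ are outside the set on which the test lives, and the longer ones are excluded by the choice of $\tau$.

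For $(x,o)\in X\times\cA$ and $A\subseteq\theta$ with $|A|\le\chi$ let $E(x,o,A)$ be the set of all stages $\eta$ such that $A\subseteq\eta$, the task of $\eta$ ends with $x,o$, and
\[
	\Delta(p_\zeta,p_\eta)=\Delta\bigl(p_\zeta,(b,x)\bigr)\quad\text{for all }\zeta\in A\,.
\]
This set is nonempty. To see this, let $\delta(\zeta)$ be the right-hand side and consider a stage $\eta\supseteq A$ with task $(A,\delta,x,o)$. The word $b$ shows that the search for $h$ was successful at this stage.

Call the map $z\longmapsto\Delta(p_\eta,(b,z))$ from $X$ to $\cC$ the \emph{pattern} of $\eta$. There are at most $\chi$ patterns. For every $(x,o)$ some pattern occurs in all the sets $E(x,o,A)$. Otherwise we could choose for each pattern a set $A$ for which it does not occur, and the union $A'$ of these sets would satisfy $E(x,o,A')=\varnothing$. Let $\Gamma(x,o,\cdot)$ be such a pattern.

Given the pairs $(z_u,o_u)$, we choose by recursion along $\prec$ stages
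\[
	\eta(v)\in E\bigl(z_v,o_v,\{\eta(u)\colon u\prec v\}\bigr)
\]
with pattern $\Gamma(z_v,o_v,\cdot)$, and we put $y_v=p_{\eta(v)}$. Then~\ref{it:ba} and~\ref{it:bc} hold by construction, and for $u\prec v$ we have $\Delta(y_u,y_v)=\Delta(y_u,(b,z_v))=\Gamma(z_u,o_u,z_v)$.
\end{proof}

For $\bff\in\cA^{(2n+1)}$ let $\bar\bff=(f_1,\dots,f_{2n})$. We apply the richness of $\cA$ to the colouring
\[
	c'(x,\bff,z)=\Gamma(x,f_{2n+1},z)(\bar\bff)\in\cP(\kappa)\,.
\]
This yields points $x_s$ for $s\in V(G_r)$, charts $e_0\le\dots\le e_{2n+1}$, and sequences $\bff^u\in\cA^{(2n+1)}$ for $u\in V(G_{r+1})$. With the convention $*^-=*$ we feed the pairs
\[
	(z_u,o_u)=(x_{u^-},f^u_{2n+1})
\]
into Claim~\ref{clm:branch} and obtain points $y_u=(h_u,x_{u^-})$. We shall show that these points witness the richness of $\cB$ for $c$.

For $u\prec v$ write $\phi_{u,v}=\phi_{y_u,\bar\bff^u,y_v}$. Claim~\ref{clm:branch}\ref{it:bb} says that $D(\phi_{u,v})=c'(x_{u^-},\bff^u,x_{v^-})$. Combined with~\eqref{eq:shift} and with~\ref{R3} for $u=w^-$, this gives
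\begin{equation}\label{eq:D}
	D(\phi_{w^-,w^+})=D(\phi_{*,w^+})\quad\text{for every }w\in[\lambda]^{r+2}\,.
\end{equation}

Let $\pi_0\in P(I)$ be the map $b\rest\xi\longmapsto b(\xi)$, where $\xi<\ell(b)$. Let $T$ consist of all pairs $(w,i)$ with $w\in[\lambda]^{r+2}$ and $i\in D(\phi_{w^-,w^+})$, the index $(w,i)$ carrying the test $\phi_{w^-,w^+}$ and the colour~$i$. Finally, let $\Psi=\{\phi_{*,v}\colon v\in[\lambda]^{r+1}\}$. By Claim~\ref{clm:branch}\ref{it:bc} we can apply Lemma~\ref{lem:select}\ref{it:sb}, and we obtain maps $\pi_k$ and sequences $\bs^{(w,i)}$, $\bs^*$. We define charts in $\cB$ by
\begin{align*}
	E_k&=F(\pi_k,e_k,e_{2n-k})&&(0\le k\le n)\,,\\
	F^{w,i}_k&=F\bigl(\sigma_k^{(w,i)},f^{w^-}_k,f^{w^-}_{2n+1-k}\bigr)&&(1\le k\le n)\,,\\
	F^*_k&=F\bigl(\sigma^*_k,f^*_k,f^*_{2n+1-k}\bigr)&&(1\le k\le n)\,.
\end{align*}
For all $u\in V(G_{r+1})$ and $1\le k\le n$, condition~\ref{R2} for $\cA$ tells us that
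\[
	e_{k-1}\le f^u_k\le e_k\le e_{2n-k}\le f^u_{2n+1-k}\le e_{2n+1-k}\,.
\]
So Claim~\ref{clm:F}\ref{it:Fb} yields
\begin{equation}\label{eq:inter}
	E_{k-1}\le F^{w,i}_k\le E_k\quad\text{and}\quad E_{k-1}\le F^*_k\le E_k\,.
\end{equation}

By Claim~\ref{clm:branch}\ref{it:ba}, each word $h_v$ follows $\pi_0$ throughout, and the letter $\pi_0(h_v)$ has the form $(x_{v^-},f^v_{2n+1},\tau)$. In particular, this letter is above $e_{2n}$. Hence $y_v\in\dom E_0$ and $E_0(y_v)=e_0(x_{v^-})$. Due to~\eqref{eq:shift} the map $v\longmapsto v^-$ is a homomorphism from $G_{r+1}$ to $G_r$. Thus the points $y_v$ and the chart $E_0$ satisfy~\ref{R1}.

It remains to compute the colours. Let $u\prec v$ and let $\bs$ be an increasing sequence in $P(I)$ whose terms extend $\pi_0$. When $\phi_{u,v}(\bs)$ is evaluated according to~\eqref{eq:test}, the map entering the $k$-th chart agrees with $\sigma_k$ except at $h_v$. There the value $\pi_0(h_v)$ is replaced by $(x_{v^-},f^u_{2n},0)$. Since $e_{2n}\ge f^u_{2n}$, both letters are above $f^u_{2n+1-k}$, and by Claim~\ref{clm:F}\ref{it:Fc} the replacement has no effect on the chart. Consequently, for every $(w,i)\in T$ we have
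\[
	c(y_{w^-},\bF^{w,i},y_{w^+})=\phi_{w^-,w^+}(\bs^{(w,i)})=i\,,
\]
and for every $w\in[\lambda]^{r+2}$ the colour
\[
	i(w)=c(y_*,\bF^*,y_{w^+})=\phi_{*,w^+}(\bs^*)
\]
belongs to $D(\phi_{*,w^+})$. By~\eqref{eq:D} the pair $(w,i(w))$ lies in $T$, so we may put $\bF^w=\bF^{w,i(w)}$. Then~\ref{R3} holds by the last two displays, and~\ref{R2} holds by~\eqref{eq:inter}. Therefore $\cB$ is $(r+1,n,\kappa)$-rich.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $\kappa$ and $m$ we set $\lambda=\beth_{3m-1}(\kappa)^+$ and $r_0=2m+1$, and we take $\Omega$ from Lemma~\ref{lem:omega}. Proposition~\ref{prop:atlas} provides an $m$-flat, $(3m,1,\kappa)$-rich atlas $\cA$ on some set $X$. Let $H$ be the graph on $X$ in which two points are adjacent if some chart in $\cA$ sends them to adjacent vertices of $\Omega$.

If $S\subseteq X$ has at most $m$ elements, then the map $d$ given by flatness is a homomorphism from $H[S]$ to a subgraph of $\Omega$ with at most $m$ vertices. This proves~\ref{it:m2}.

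Now let $\gamma\colon E(H)\lra\kappa$ be any colouring. Put $c(x,\bff,y)=\gamma(xy)$ if $xy\in E(H)$, and $c(x,\bff,y)=0$ otherwise. Richness gives points $x_s$ for $s\in V(G_{3m})$. By~\ref{R1} the map $s\longmapsto x_s$ is a homomorphism from $G_{3m}$ to $H$, and by~\ref{R3} we have
\[
	\gamma(x_{u^-}x_{u^+})=\gamma(x_*x_{u^+})\quad\text{for all }u\in[\lambda]^{3m+1}\,.
\]
By the choice of $\lambda$, the colouring $s\longmapsto\gamma(x_*x_s)$ of $[\lambda]^{3m}$ has a homogeneous set $u$ of size $3m+1$. The triangle $x_*x_{u^-}x_{u^+}$ is monochromatic, which proves~\ref{it:m1}.
\end{proof}

For the corollaries we need the opposite direction. It is a standard consequence of the theorem of Erd\H os and Hajnal~\cite{EH66} that, for finite $n$, every $K_{n,n}$-free graph is countably chromatic.

\begin{lem}\label{lem:oblig}
Every graph $H$ with $H\lra(K_3)_{\aleph_0}$ contains all finite $3$-colourable graphs.
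\end{lem}

\begin{proof}
Fix $n\ge1$. We show by induction on $\nu=|V(H)|$ that the edges of every $K_{n,n,n}$-free graph $H$ can be coloured by natural numbers without monochromatic triangles. This is clear for countable $\nu$, so let $\nu$ be uncountable.

Call a set of vertices \emph{closed} if, together with any copy of $K_{n,n}$, it contains all common neighbours of the vertices of this copy. There are fewer than $n$ such neighbours. Enumerate $V(H)$ in order type $\nu$, and let $V_\alpha$ be the closure of the first $\alpha$ vertices. These sets form a continuous increasing chain and have size less than $\nu$.

We colour the edges inside each block $V_{\alpha+1}\setminus V_\alpha$ with even numbers, using the induction hypothesis. If $v\in V_{\alpha+1}\setminus V_\alpha$, then the neighbours of $v$ in $V_\alpha$ span a $K_{n,n}$-free graph. We colour its vertices properly with odd numbers and give each edge $uv$ with $u\in V_\alpha$ the colour of $u$.

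Consider a triangle and the last block that it meets. If this block contains one of its vertices, then the two edges at this vertex have different colours. If it contains two, then both parities occur. If it contains all three, then the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:oblig}]
If $H\lra(F)_\kappa$, then $H\lra(K_3)_{\aleph_0}$, and by Lemma~\ref{lem:oblig} all finite $3$-colourable graphs occur in $H$.

Conversely, let $Q$ be a finite graph that is not $3$-colourable. The graph $H$ given by Theorem~\ref{thm:main} for $m=|V(Q)|$ is $Q$-free. In every $\kappa$-colouring of its edges some colour class~$H'$ satisfies $H'\lra(K_3)_{\aleph_0}$, for otherwise $H$ would be a union of $\kappa\cdot\aleph_0=\kappa$ triangle-free graphs. By Lemma~\ref{lem:oblig} this class contains $F$. Hence $H\lra(F)_\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pairs}]
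By Corollary~\ref{cor:oblig}, clause~\ref{it:sepb} in the definition of separating pairs holds for $(Q,K_3)$ if and only if $Q$ is $3$-colourable. It remains to show that clause~\ref{it:sepa} holds if and only if $Q$ has a $K_4$ minor. Forests of triangles have no $K_4$ minor,so one implication follows from Theorem~\ref{thm:grt}.

Suppose that $Q$ has no $K_4$ minor. Then it is contained in a finite graph $Q'$ that arises from an edge by repeatedly joining a new vertex to both ends of an existing edge (see~\cite[Proposition~7.3.1]{Di}). Let $q=|V(Q')|$ and $H\lra(K_3)_q$. By compactness $H$ has a minimal finite subgraph $H'$ with $H'\lra(K_3)_q$. Every edge $e$ of $H'$ lies in at least $q$ triangles of $H'$, since otherwise a $q$-colouring of $H'-e$ without monochromatic triangles could be extended to~$e$. Therefore $Q'$ can be embedded into $H'$ one vertex at a time, and $H$ contains~$Q$.
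\end{proof}

\end{document}
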